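\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Sharp superdiffusivity on the Manhattan lattice]{Sharp superdiffusivity of random walk on the randomly-oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each axis-parallel line of $\Z^d$ an independent uniform orientation, and let a random walk follow these orientations. We prove that its mean-square displacement at time $t$ is of order $t^{4/3}$ in two dimensions and of order $t\sqrt{\log t}$ in three. The upper and lower bounds match up to constants and hold at every time $t\ge2$. This confirms predictions of Redner and of Ledger, T\'oth and Valk\'o.
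\end{abstract}

\maketitle

\section{Introduction, notation and results}

For $x\in\Z^d$ and $1\le i\le d$, let $\omega(i,x)\in\{-1,1\}$ be a sign attached to the line $\{x+ne_i:n\in\Z\}$. The signs of different lines are independent and uniform. Given $\omega$, the walk $X_t$ starts at the origin and jumps from $x$ to $x+\omega(i,x)e_i$ at rate one for each $i$. Averaging over both the walk and the signs, put
\[
E(t):=\E|X_t|^2,\qquad \wh E(\lambda):=\int_0^\infty e^{-\lambda t}E(t)\,dt .
\]

Redner \cite{Red} introduced the planar model and predicted displacements of order $t^{2/3}$; see also \cite{BGKPR}. Ledger, T\'oth and Valk\'o \cite{LTV} proved that, as $\lambda\to0$,
\[
\lambda^{-9/4}\lesssim\wh E(\lambda)\lesssim\lambda^{-5/2}\quad(d=2),\qquad
\log\log\tfrac1\lambda\lesssim\lambda^2\wh E(\lambda)\lesssim\log\tfrac1\lambda\quad(d=3).
\]
They conjectured that $E(t)\asymp t^{4/3}$ and $E(t)\asymp t\sqrt{\log t}$, respectively. For $d=3$, Nguyen \cite{Ng} recently showed that $\lambda^2\wh E(\lambda)$ is of order $\sqrt{\log(1/\lambda)}$ up to factors $(\log\log(1/\lambda))^{\pm(2+\eps)}$. For $d=2$ we know of no improvement of either exponent. Our main theorem proves both conjectures.

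\begin{thm}\label{main}
There is a finite constant $C$ such that for all $t\ge2$
\[
\begin{array}{cl}
C^{-1}t^{4/3}\le E(t)\le Ct^{4/3}&\text{if }d=2,\\[3pt]
C^{-1}t\sqrt{\log t}\le E(t)\le Ct\sqrt{\log t}&\text{if }d=3.
\end{array}
\]
In particular, as $\lambda\to0$, $\wh E(\lambda)\asymp\lambda^{-7/3}$ if $d=2$ and $\wh E(\lambda)\asymp\lambda^{-2}\sqrt{\log(1/\lambda)}$ if $d=3$.
\end{thm}

For $d\ge4$ the walk is diffusive \cite{KT}, so the order of $E(t)$ is now known in every dimension. We do not obtain limiting constants or a scaling limit. For diffusions in self-similar incompressible flows, Armstrong, Bou-Rabee and Kuusi \cite{ABK} identified the polynomial exponent when it is sufficiently close to the diffusive one. The planar Manhattan lattice has no such small parameter.

Bou-Rabee and Peres \cite{BP} proved that the planar walk is transient. Our argument also gives a rate of decay for the quenched Green function $\Gamma(z,z'):=\int_0^\infty P^\omega_z(X_t=z')\,dt$. Throughout, $\|\cdot\|_p$ is the $L^p$ norm over the environment.

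\begin{thm}\label{green}
If $d=2$, then $\|\Gamma(z,z')\|_p\le C_p(1+|z-z'|)^{-1/2}$ for all $z,z'\in\Z^2$ and $1\le p<\infty$.
\end{thm}

The paper \cite{LTV} also considers a variant of the Matheron--de Marsily (MdM) model \cite{MdM} on $\Z^3$, with $d_{\rm fix}=2$ oriented directions and $d_{\rm free}=1$ free direction. Here the jumps in the third direction are replaced by jumps $\pm e_3$, each of rate $1/2$. It is shown there that $\lambda^2\wh E(\lambda)$ lies between constant multiples of $\sqrt{\log(1/\lambda)}$ and $\log(1/\lambda)$, and the following is predicted.

\begin{thm}\label{mdm}
In the MdM model with $d_{\rm fix}=2$, $d_{\rm free}=1$ we have $E(t)\asymp t(\log t)^{2/3}$ for $t\ge2$.
\end{thm}

\subsection*{Notation and outline of the proof}
Constants $c,C>0$ may change from line to line. We start from the setting of \cite{LTV}. Let $\pi$ be the law of $\omega$, and let $\tau_i$ be the shift by $e_i$, acting on $L^2(\pi)$. The environment $\eta_t$ seen from the walker is a stationary Markov process. Its generator $G=S+A$ has symmetric and antisymmetric parts
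\[
S=\tfrac12\sum_i(\tau_i+\tau_i^{-1}-2),\qquad A=\tfrac12\sum_i\omega(i,0)(\tau_i-\tau_i^{-1}).
\]
In the MdM model the term $i=3$ is absent from $A$. For $\lambda>0$ let $\|\psi\|_\pm^2:=(\psi,(\lambda-S)^{\pm1}\psi)_\pi$, and put
\[
\phi:=\omega(1,0),\qquad u:=(\lambda-G)^{-1}\phi,\qquad D(\lambda):=(\phi,u)_\pi=\|u\|_+^2 .
\]
The next lemma, whose first part is standard (compare \cite{LTV,TTV}), reduces the problem to estimates in $\lambda$.

\begin{lem}\label{transfer}
\begin{enumerate}[(i)]
\item $E(t)\le Ct(1+D(1/t))$ and $\lambda^2\wh E(\lambda)\ge D(\lambda)-1$.
\item Let $\Phi(t)/t$ be positive and nondecreasing on $[2,\infty)$. If $E(t)\le C\Phi(t)$ for $t\ge2$, and $\lambda\wh E(\lambda)\ge c\Phi(1/\lambda)$ for small $\lambda$, then $E(t)\ge c'\Phi(t)$ for $t\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first coordinate $X^1_t$ is the sum of $I_t=\int_0^t\phi(\eta_s)ds$ and a martingale of variance $t$. The Laplace transform of $\E I_t^2$ is $2\lambda^{-2}D(\lambda)$, which gives the second bound in (i). Moreover,
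\[
I_t=\lambda\int_0^tu(\eta_s)ds+u(\eta_0)-u(\eta_t)+N_t,
\]
where $N_t$ is a martingale of variance $2t(u,-Su)_\pi$. Taking $\lambda=1/t$ gives the first bound.

Since $X$ has stationary increments, $\sqrt{E(\cdot)}$ is subadditive. Hence $E(s)\le2(s/t)^2E(t)+C\Phi(t)$ for all $s\ge0$ and $t\ge2$. With $\lambda=\eps/t$ we get
\[
c\eps^{-1}\Phi(t)\le\lambda\wh E(\lambda)\le4\eps^{-2}E(t)+C\Phi(t).
\]
A small fixed $\eps$ gives (ii).
\end{proof}

The main work is in Section \ref{s:harm}. There we show that, for $d=2$, a harmonic function with unit oscillation on a box of side $L$ has energy at least of order $\sqrt L$. If the energy were much smaller, the level lines of the function would follow those of the stream function of the drift. But such lines are so scarce that the energy bound at smaller scales would then force the energy to be large. Sections \ref{s:lower} and \ref{s:upper} deduce the planar results. The reduction to a bound of this kind is in the spirit of the coarse-grained Poincar\'e inequalities of \cite{AK,ABK}. The stream function is the height function of corner percolation, whose level lines were studied by Pete \cite{Pete}. His work motivates Lemma \ref{modulus}, although we use none of his results.

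For $d=3$ we construct an explicit approximation of $u$ (Sections \ref{s:three} and \ref{s:mdm}). It uses the decomposition by degree from \cite{LQSY}, which was applied to this model in \cite{Ng,BP}. Building a corrector one scale at a time is an idea from \cite{CMOW}, and related recursive test functions appear in \cite{CGT}.

\section{Harmonic functions in two dimensions}\label{s:harm}

Let $d=2$, and write $a(y)$ and $b(x)$ for the signs of row $y$ and column $x$. Every vertex has two incoming and two outgoing edges, and the quenched generator is $\cL w(z)=\sum_{z\to z'}(w(z')-w(z))$. A function is \emph{harmonic} in a square if $\cL w=0$ at its non-boundary vertices. Let $\cE_U(w)$ be the sum of $(w(z)-w(z'))^2$ over the edges in $U$, and let $\osc_Uw=\max_Uw-\min_Uw$.

For $r$ a power of two, an \emph{$r$-box} is a set $B=z+\{0,\dots,r\}^2$ with $z\in r\Z^2$. The concentric squares of sides $2r$ and $3r$ are denoted by $2B$ and $3B$. Define
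\[
\rho(B):=\sup\{(\osc_Bw)^2:\ w\text{ harmonic in }3B,\ \cE_{3B}(w)\le1\}.
\]
This depends only on the lines that meet $3B$, and has the law of $\rho_r:=\rho(\{0,\dots,r\}^2)$.

\begin{prop}\label{key}
For every $1\le p<\infty$ we have $\|\rho_r\|_p\le C_pr^{-1/2}$.
\end{prop}

We must show that
\[
\alpha_L:=1+\max_{r\le L}\sqrt r\,\E\rho_r
\]
is bounded, and control the higher moments. In this section $B$ is an $L$-box and $r=L/K$, where $K\ge2$ is a power of two.

\subsection*{Preliminary estimates}
We use the maximum principle in the following form: if $w$ is harmonic in a square, then each vertex $z$ is joined to the boundary by a path on which $w\ge w(z)$. To see this, maximise $w$ over the vertices reachable from $z$ by directed paths along which $w$ does not decrease. Both successors of a non-boundary maximiser are again maximisers, so following a line leads to the boundary. The same statement holds for $-w$.

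\begin{lem}\label{moments}
We have $\rho_L\le C$, and $\|\rho_L\|_p\le C_p\alpha_LL^{-1/2}$ for $1\le p<\infty$.
\end{lem}

\begin{proof}
The $r$-boxes of $2B$ that are not contained in $B$ form $K/2$ rings around $B$. If $w$ is harmonic in $3B$, the maximum principle gives $\osc_Bw\le\sum_{B'}\osc_{B'}w$, where $B'$ runs over any one ring. Sum over the rings and apply Cauchy--Schwarz. As the squares $3B'\subset3B$ have bounded overlap, we get
\begin{equation}\label{avg}
\rho(B)\le CK^{-2}\sum_{B'\subset2B}\rho(B').
\end{equation}
Since $\rho_1\le2$, the case $r=1$ gives $\rho_L\le C$.

Index the boxes $B'$ by $(i,j)\in\{1,\dots,2K\}^2$, and classify them by $i\bmod4$ and $(j-i)\bmod2K$. There are $8K$ classes of $K/2$ boxes. Within a class the variables $\rho(B')$ depend on disjoint sets of lines. Rosenthal's inequality \cite{Ros} states that $\|\sum\xi_i\|_p\le C_p(\sum\E\xi_i+(\sum\E\xi_i^p)^{1/p})$ for independent $\xi_i\ge0$. With \eqref{avg} it yields
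\[
\sqrt L\,\|\rho_L\|_p\le C_p\sqrt K\,\alpha_L+C_pK^{-1/2+1/p}\sqrt r\,\|\rho_r\|_p .
\]
We may assume $p>2$. Fix $K$ so that $C_pK^{-1/2+1/p}\le1/2$, and use induction on $L$.
\end{proof}

\subsection*{Level lines and the height function}
Label each face of $\Z^2$ by its lower left corner. Let $f,g$ be the independent two-sided simple random walks with $f(0)=g(0)=0$, $f(x)-f(x-1)=b(x)$ and $g(y)-g(y-1)=a(y)$. The \emph{height} of the face $(x,y)$ is
\[
H(x,y):=g(y)-f(x).
\]
A \emph{dual path} is a sequence of adjacent faces. For a dual path $\gamma$ and a function $\varphi$ on vertices, put
\[
\int_\gamma\varphi\,dH:=\sum_{\text{steps }q\to q'}\varphi(e^+)\,(H(q')-H(q)),
\]
where $e^+$ is the head of the directed edge crossed by the step. For the anticlockwise loop around a single vertex $z$ this equals $\cL\varphi(z)$. By linearity, a closed dual path with winding numbers $\chi(z)$ satisfies
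\begin{equation}\label{stokes}
\int_\gamma\varphi\,dH=\sum_z\chi(z)\cL\varphi(z).
\end{equation}
Call a dual path in $2B$ \emph{long} if its horizontal or vertical extent is at least $L/2$, and \emph{flat} if $H$ oscillates by at most $\sqrt r$ along it. The path \emph{visits} a box if one of its faces lies in that box.

Let $w$ be harmonic in $3B$, with $\min_Bw=w(z_0)=0$ and $\max_Bw=w(z_1)=1$, where $z_0,z_1\in B$. For $0<s<1$, let $U_s$ be the component of $z_1$ in $\{w>s\}\cap2B$, and let $V_s$ be the component of $z_0$ in $2B\setminus U_s$. Connectivity ignores the orientations. The sets $V_s$ increase with $s$. Both $V_s$ and $2B\setminus V_s$ are connected, and by the maximum principle both meet the boundary of $2B$.

By planar duality, the edges between $V_s$ and $2B\setminus V_s$ are therefore exactly those crossed by a simple dual path that enters and leaves $2B$. Let $\gamma_s$ be its part inside $2B$. It has the following properties.
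\begin{itemize}
\item A face of $2B$ lies on $\gamma_s$ if and only if it has corners both in $V_s$ and outside $V_s$.
\item Each edge crossed by $\gamma_s$ has $w\le s$ at one end and $w>s$ at the other.
\item The path $\gamma_s$ visits $B$, because it separates $z_0$ from $z_1$. In particular it is long.
\end{itemize}

\begin{lem}\label{flat}
Given $\eps\in(0,1)$ and $K$, there is $\alpha^*$ such that the following holds with probability at least $1-\eps$ whenever $\alpha_L\ge\alpha^*$. For every $w$ as above with
\begin{equation}\label{small}
\cE:=\cE_{3B}(w)\le\frac{\sqrt L}{\eps\alpha_L},
\end{equation}
the path $\gamma_s$ is flat for a set of $s\in(0,1)$ of measure at least $1/2$.
\end{lem}

\begin{proof}
Put $\theta=\sqrt r/5$. We choose powers of two $4\le K_1\le K_2$, depending only on $\eps$ and $K$, and write $r_i=L/K_i$. As $\alpha_L\le C\sqrt L$, a large $\alpha^*$ ensures that $L\ge K_2$. By the maximal inequality for simple random walk, we can fix $K_1$ so that with probability at least $1-\eps/2$
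\begin{equation}\label{cont}
|H(q)-H(q')|\le\theta\quad\text{for all faces $q,q'$ of $2B$ with }|q-q'|_\infty\le2r_1 .
\end{equation}

\emph{Step 1: a grid.} For an offset $\xi$, the \emph{grid} consists of the faces $(x,y)$ of $2B$ with $x\equiv\xi$ or $y\equiv\xi\pmod{r_1}$. The $r_2$-boxes cut its rows and columns into $N=8K_1K_2$ straight \emph{segments}. Let $h(B')$ be one plus the oscillation of $H$ over the faces of $B'$, and set
\[
Y(\varphi):=\sum_{B'}h(B')\osc_{B'}\varphi .
\]
The sum is over all boxes of side at most $r_2$ that contain a face of the grid.

An $\ell$-box contains a grid face for at most $2\ell$ of the $r_1$ offsets. Averaging over $\xi$ and using Cauchy--Schwarz, we find an offset, depending on $w$, for which $Y(w)\le CZ\sqrt{\cE}$. Here
\[
Z:=\frac1{r_1}\sum_{\ell\le r_2}\ell\,\Big(\sum_{\ell\text{-boxes }B'\subset2B}h(B')^2\rho(B')\Big)^{1/2},
\]
and $\ell$ runs over powers of two. Lemma \ref{moments} and $\|h(B')\|_4\le C\sqrt\ell$ give $\E Z\le CK_1\alpha_L^{1/2}r_2^{1/4}$. By Markov's inequality and \eqref{small}, with probability at least $1-\eps/2$ we have $Y(w)\le C\eps^{-3/2}K_1K_2^{-1/4}\sqrt L$ for every admissible $w$. Choose $K_2$, then put $\delta=1/(10N+10)$, and then choose $\alpha^*$, so that
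\begin{equation}\label{choices}
Y(w)\le\theta/80,\qquad\cE\le\delta\theta/80 .
\end{equation}
The rest of the proof is deterministic.

If $\gamma$ is a straight path inside one segment, we have a discrete form of Young's estimate \cite{You}:
\begin{equation}\label{young}
\Big|\int_\gamma\varphi\,dH\Big|\le\theta\|\varphi\|_\infty+2Y(\varphi).
\end{equation}
Indeed, for each step consider the nested boxes of sides $1,2,\dots,r_2$ that contain the face it enters. Write $\varphi(e^+)$ as a telescoping sum of the values of $\varphi$ at their lower left corners. The largest box contributes at most $\theta\|\varphi\|_\infty$, by \eqref{cont}. The difference between a box $B'$ and one of its two children along the segment is at most $\osc_{B'}\varphi$. It is multiplied by a sum of consecutive increments of $H$, which is at most $h(B')$. The last difference, between $\varphi(e^+)$ and the corner of the $1$-box, is bounded in the same way.

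\emph{Step 2: good levels.} Let $\Lambda(s)=\sum|w(e^+)-s|$, summed over the edges of $2B$ with $w\le s$ at one end and $w>s$ at the other. Then $\int\Lambda(s)\,ds\le\cE/2$. At a vertex where $w$ is harmonic, $\cL(w-s)^+$ equals the contribution of its outgoing edges to $\Lambda(s)$. Thus $\varphi_s:=\min\{(w-s)^+,\delta\}$ satisfies
\begin{equation}\label{mass}
\sum_z|\cL\varphi_s(z)|\le\Lambda(s)+\Lambda(s+\delta),
\end{equation}
where $z$ runs over the non-boundary vertices of $2B$. Also $\int Y(\varphi_s)\,ds=\delta Y(w)$. Since $V_s$ is increasing, the set of $s$ for which $\gamma_s$ meets a given segment is an interval. Hence, outside a set of $s\in(0,1)$ of measure at most $4/10$, the following hold:
\begin{itemize}
\item $s':=s+\delta<1$, and $\gamma_{s'}$ meets every segment that $\gamma_s$ meets;
\item $\Lambda(s)\le5\cE$, $\Lambda(s')\le5\cE$ and $Y(\varphi_s)\le10\delta Y(w)$.
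\end{itemize}
We show that $\gamma_s$ is flat for each such $s$.

\emph{Step 3: a closed contour.} Take two segments met by $\gamma_s$. In the $i$th one, choose a shortest straight path from a face $q_i\in\gamma_s$ to a face $q_i'\in\gamma_{s'}$, and call it a \emph{cut}. All faces of the cut other than $q_i$ have their corners on the same side of $\gamma_s$. This side is the complement of $V_s$, because $q_i'$ has a corner outside $V_{s'}$. Likewise, all faces other than $q_i'$ have their corners in $V_{s'}$. So the cuts cross only edges with both ends in $W:=V_{s'}\setminus V_s$.

Form a closed path from the two cuts, the part of $\gamma_s$ between $q_1$ and $q_2$, and the part of $\gamma_{s'}$ between $q_2'$ and $q_1'$. Its winding number $\chi$ vanishes on the boundary of $2B$ and outside $2B$. It therefore vanishes on the connected sets $V_s$ and $2B\setminus V_{s'}$, none of whose inner edges are crossed. From a vertex of $W$, move horizontally until leaving $W$ or reaching the boundary of $2B$. This crosses each cut at most once and the rest of the contour at most once. Hence $|\chi|\le3$.

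Along $\gamma_s$ we have $|\varphi_s(e^+)|\le|w(e^+)-s|$, and along $\gamma_{s'}$ we have $|\varphi_s(e^+)-\delta|\le|w(e^+)-s'|$. Now \eqref{stokes}, \eqref{young} and \eqref{mass} give
\[
\delta|H(q_1')-H(q_2')|\le4\big(\Lambda(s)+\Lambda(s')\big)+2\delta\theta+4Y(\varphi_s)\le3\delta\theta ,
\]
where the last inequality uses \eqref{choices}. As $\gamma_s$ is long, each of its faces is within distance $r_1$ of a grid face on $\gamma_s$. It is thus within distance $2r_1$ of the face $q'$ chosen in the corresponding segment. By \eqref{cont}, $H$ oscillates by at most $5\theta=\sqrt r$ along $\gamma_s$.
\end{proof}

\subsection*{Flat paths are scarce}
We first need an estimate for two independent simple random walks on $\Z$. Say that they \emph{cover an interval $\beta$ within $\kappa$} if, when each walk is stopped on hitting an endpoint of $\beta$, each endpoint has been approached to within distance $\kappa$ by at least one of them.

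\begin{lem}\label{cover}
Let $\kappa\ge1$ be an integer. Let $0\in\beta_0\subset\dots\subset\beta_N$ be integer intervals of lengths $\ell_j=\ell_0+j$, where $1\le\ell_0\le\kappa$. If both walks start in $\beta_0$, the probability that they cover every $\beta_j$ within $\kappa$ is at most $C\kappa/\ell_N$.
\end{lem}

\begin{proof}
Let $A_j$ be the event that $\beta_0,\dots,\beta_j$ are covered. Put $p_j=\Pp(A_j)$ and $P^*=\max_j\ell_jp_j$. Let $\Delta_j\in\{0,\ell_j\}$ be the distance between the walks when both are stopped at the ends of $\beta_j$, and put $q_j=\Pp(A_j,\Delta_j=0)$.

By the gambler's ruin formula, the conditional mean of $\Delta_{j+1}$ is $\ell_j$ if $\Delta_j=\ell_j$, and is at most $2$ if $\Delta_j=0$. Therefore, for $i\le n$,
\begin{equation}\label{ruin}
\ell_np_n=\E[\Delta_n;A_n]+\ell_nq_n\le\ell_i+2\sum_{i\le j<n}q_j+\ell_nq_n .
\end{equation}

To bound $q_j$, write $\beta_j=[-m,M]$. By symmetry it suffices to consider the case that both walks stop at $M$. If $m\le4\kappa$, this has probability at most $(5\kappa/\ell_j)^2$. Otherwise take $i$ with $\ell_i=\lfloor m/2\rfloor$. Until they are stopped at the ends of $\beta_i$, the walks stay in $[-m/2,m/2]$. After that, one of them must reach $-m+\kappa$ and then hit $M$ before $-m$. The other must also hit $M$ before $-m$. Together with $A_i$, this has probability at most
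\[
2p_i\,\frac\kappa{\ell_j}\,\frac{3m}{2\ell_j}\le\frac{9\kappa P^*}{\ell_j^2}.
\]
So $q_j\le C\kappa(\kappa+P^*)/\ell_j^2$. Apply \eqref{ruin} with $\ell_i=C_1\kappa$, and use $p_n\le1$ for smaller indices. This gives $P^*\le C_1\kappa+CC_1^{-1}(\kappa+P^*)$. A large integer $C_1$ gives $P^*\le C\kappa$.
\end{proof}

The next lemma is a bound of extremal length type. A single application of Lemma \ref{cover} would give it with a constant in place of $\eps^2$. The gain comes from selecting many different points at which a flat path crosses a given column.

\begin{lem}\label{modulus}
For every $\eps\in(0,1)$ there is $K$ such that, for all large $L$, there are random weights $\mu(B')\ge0$ on the $r$-boxes of $2B$ with the following properties.
\begin{enumerate}[(i)]
\item With probability at least $1-\eps$, the boxes visited by any long flat path have total weight at least $1$.
\item $\E\sum_{B'}\mu(B')^2\rho(B')\le\eps^2K^{-1/2}\|\rho_r\|_2$.
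\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat paths of horizontal extent at least $L/2$. The general case follows by replacing $\eps$ with $\eps/2$ and adding the weights obtained by exchanging the axes. We choose constants $\eps_0$, $Q$, $n$, $K$ in this order, where $Q\ge16$ is a power of two. Let $R_0$ be the largest power of two not exceeding $\eps_0\sqrt L$, and let $R_j=Q^{-2j}R_0$. For large $L$, the numbers $R_0,\dots,R_{n+1}$ are integers.

\emph{Step 1: good columns.} Fix a column $x_0$ of faces and put $F(x)=f(x)-f(x_0)$. Let $x_-(R)$ and $x_+(R)$ be the first points to the left and right of $x_0$ at which $|F|=R$. Put $I(R)=[x_-(R),x_+(R)]$. Call $R$ \emph{rising} if $F$ hits $R$ before $-R/Q$ on the right of $x_0$, and hits $-R$ before $R/Q$ on the left. Call $x_0$ \emph{good} if $I(R_0)\subset[x_0-L/8,x_0+L/8]$ and at least $Q$ of $R_1,\dots,R_n$ are rising.

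The first condition holds with probability at least $1-\eps/64$ if $\eps_0$ is small. Given $F$ on $I(R_{j+1})$, the scale $R_j$ is rising with probability at least $(2Q)^{-2}$. So for each $Q$ we can choose $n$ such that $x_0$ is good with probability at least $1-\eps/32$.

For a rising $R$ define
\[
I^+(R)=[x_-(R/Q),x_+(R)],\qquad I^-(R)=[x_-(R),x_+(R/Q)].
\]
Then $R\in F(I^+(R))\subset[-R/Q,R]$ and $-R\in F(I^-(R))\subset[-R,R/Q]$.

If $x_0$ is good, let $R^{(1)},\dots,R^{(Q)}$ be the $Q$ largest rising scales among $R_1,\dots,R_n$. For $1\le i\le Q$ choose a chain $\mathcal C_i$ of intervals, depending only on $f$, which grows from $\{x_0\}$ to $I(R_0)$ one point at a time. We require that it contain $I(R^{(k)}/Q)$ and $I(R^{(k)})$ for every $k$, the interval $I^+(R^{(i)})$, and $I^-(R^{(k)})$ for every $k\ne i$.

\emph{Step 2: the weights.} Mark the leftmost column of faces in each of the $2K$ columns of $r$-boxes in $2B$. Let $B'$ be an $r$-box whose marked column $x_0$ is good. Let $y_-<y\le y_+$ be the rows of vertices of $3B'$. Put
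\[
\bar g=g-g(y_-),\qquad\kappa=\lceil\sqrt r\,\rceil+\osc_{[y_-,y_+]}g,\qquad\beta(I)=F(I)+[-2\kappa,2\kappa].
\]
Let $\mathcal F$ be generated by $f$ and by the increments of $g$ in $[y_-,y_+]$. Then $\rho(B')$, $\kappa$ and the chains are $\mathcal F$-measurable. Given $\mathcal F$, the sequences $(\bar g(y_++j))_{j\ge0}$ and $(\bar g(y_--j))_{j\ge0}$ are independent simple random walks started in $[-\kappa,\kappa]$. Let $\mathcal A_i(B')$ be the event that they cover $\beta(I)$ within $5\kappa$ for every $I\in\mathcal C_i$. Define
\[
\mu(B')=\frac8{KQ}\sum_{i=1}^Q\one_{\mathcal A_i(B')},
\]
and put $\mu(B')=0$ if the marked column is not good.

Suppose that the horizontal range of a flat path contains $I(R_0)$, and fix $i$. A path whose horizontal range contains an interval has a subpath with exactly that range. So there are nested subpaths whose horizontal ranges are the intervals of $\mathcal C_i$. Let $(x_0,y_0)$ be a face of the innermost one, and let $B'$ be the $r$-box containing it. By flatness, $|\bar g(y)-F(x)|\le\kappa$ at every face $(x,y)$ of the path.

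Let $J\ni y_0$ be the vertical range of the subpath belonging to $I\in\mathcal C_i$. Then $\bar g(J)$ lies in the interior of $\beta(I)$ and comes within $3\kappa$ of both endpoints. For $y\in J\cap[y_-,y_+]$, the value $\bar g(y)$ is within $2\kappa$ of the starting points of the walks. For any other $y\in J$, this value is taken by one of the walks before it is stopped. Hence $\mathcal A_i(B')$ occurs.

As this holds for each $i$, the path collects weight at least $8/K$ in this column of boxes. A path of horizontal extent at least $L/2$ extends by $L/8$ on both sides of at least $K/4$ marked columns. By Markov's inequality, with probability at least $1-\eps/2$ at most $K/8$ marked columns are not good. This proves (i).

\emph{Step 3: the second moment.} Condition on $\mathcal F$. Consecutive intervals $\beta(I)$ along a chain differ by at most one point. So Lemma \ref{cover} gives $\Pp(\mathcal A_i\mid\mathcal F)\le C\kappa/R_0$. We claim that
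\begin{equation}\label{pair}
\Pp(\mathcal A_i\cap\mathcal A_k\mid\mathcal F)\le\frac{C\kappa}{QR_0}\qquad\text{if $i\ne k$ and }\kappa\le R_{n+1}.
\end{equation}
Put $R=R^{(i)}$ and $R'=R/Q\ge\kappa$. We run the walks in three stages.

First stop them at the ends of $\beta(I(R'))\subset[-3R',3R']$. By Lemma \ref{cover}, the requirements of $\mathcal A_i$ up to this interval are met with probability at most $C\kappa/R'$.

Next run them to the ends of $\beta(I(R))$. Since $I^+(R)\in\mathcal C_i$, one walk must reach $R-3R'$ without going below $-3R'$. Since $I^-(R)\in\mathcal C_k$, one walk must reach $-R+3R'$ without going above $3R'$. These must be different walks, so the conditional probability is at most $2(7/Q)^2$.

Finally restart the walks from the ends of $\beta(I(R))$, an interval of length at most $3R$. On $\mathcal A_i$ the restarted walks cover all later intervals within $3R+5\kappa\le4R$. By Lemma \ref{cover} this has conditional probability at most $CR/R_0$. The product of the three bounds is \eqref{pair}.

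It follows that
\[
\E[\mu(B')^2\mid\mathcal F]\le CK^{-2}\frac{\kappa}{R_0}\big(Q^{-1}+\one\{\kappa>R_{n+1}\}\big).
\]
We have $\|\kappa\|_4\le C\sqrt r$, and so $\Pp(\kappa>R_{n+1})\le CQ^{2n+2}\eps_0^{-1}K^{-1/2}$. Summing over the $4K^2$ boxes and using H\"older's inequality,
\[
\E\sum_{B'}\mu(B')^2\rho(B')\le C\eps_0^{-1}K^{-1/2}\Big(Q^{-1}+\big(Q^{2n+2}\eps_0^{-1}K^{-1/2}\big)^{1/4}\Big)\|\rho_r\|_2 ,
\]
with an absolute constant $C$. Taking $Q$ large, then $n$ as in Step 1, and then $K$ large proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Fix a small $\eps$ and take $K$ from Lemma \ref{modulus}. Suppose that $\alpha_L$, and hence $L$, is large enough for Lemmas \ref{flat} and \ref{modulus} to apply. The constants below do not depend on $\eps$.

If $\sqrt L\rho(B)>\eps\alpha_L$, there is a harmonic $w$ with $\min_Bw=0$ and $\max_Bw=1$ that satisfies \eqref{small}. The set of $s$ for which $\gamma_s$ visits $B'$ has measure at most $\osc_{B'}w$. So on the events of the two lemmas,
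\[
\frac12\le\sum_{B'}\mu(B')\osc_{B'}w\le C\Big(\sum_{B'}\mu(B')^2\rho(B')\Big)^{1/2}\cE^{1/2}.
\]
This forces $\sum\mu(B')^2\rho(B')\ge c\eps\alpha_L/\sqrt L$. By Lemmas \ref{modulus} and \ref{moments}, the mean of this sum is at most $C\eps^2\alpha_L/\sqrt L$. Therefore $\Pp(\sqrt L\rho(B)>\eps\alpha_L)\le C\eps$. Cauchy--Schwarz and Lemma \ref{moments} now give
\[
\sqrt L\,\E\rho_L\le(\eps+C\sqrt\eps)\alpha_L\le\alpha_L/2
\]
once $\eps$ is small enough. Thus $\alpha_L=\alpha_{L/2}$ whenever $\alpha_L$ exceeds a fixed constant. So $\alpha_L$ is bounded, and Lemma \ref{moments} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{green} and of the lower bound for $d=2$}\label{s:lower}

\begin{proof}[Proof of Theorem \ref{green}]
By translation invariance we may take $z'=0$. Let $N=2^{J+2}$, and let $v$ solve $\cL v=-\one_{\{0\}}$ in $(-N,N)^2$ with $v=0$ elsewhere. Then $v\ge0$, and $v$ increases to $\Gamma(\cdot,0)$ as $J\to\infty$.

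For $0\le s<s'$ let $\Theta$ be the convex function with $\Theta(0)=0$ and $\Theta'(x)=\min\{(x-s)^+,s'-s\}$. It satisfies
\[
\Theta(y)-\Theta(x)-\Theta'(x)(y-x)\ge\tfrac12(\Theta'(y)-\Theta'(x))^2 .
\]
Sum this over all edges $z\to z'$, with $x=v(z)$ and $y=v(z')$. The terms in $\Theta$ cancel, because in-degrees equal out-degrees. We obtain
\begin{equation}\label{trunc}
\cE_{\Z^2}(\Theta'(v))\le2(s'-s),\quad\text{and hence}\quad\cE_U(v)\le2\osc_Uv\quad\text{for every }U .
\end{equation}

Let $\mathsf A_0=[-2,2]^2$ and $\mathsf A_j=\{2^j\le|z|_\infty\le2^{j+1}\}$ for $j\ge1$, and put $o_j=\osc_{\mathsf A_j}v$. Since $o_0^2\le C\cE_{\mathsf A_0}(v)$, \eqref{trunc} gives $o_0\le C$.

We also have $o_{J+1}\le8$. Indeed, let $v(z)=s'>0$ with $|z|_\infty\ge N/2$. By the argument for the maximum principle, $z$ is joined to $0$ by a path on which $v\ge s'$. This path meets at least $N/2$ rows or at least $N/2$ columns. Each of them contributes at least $s'^2/(2N)$ to the energy of $\min\{v,s'\}$. So \eqref{trunc} gives $s'\le8$.

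For $1\le j\le J$, the annulus $\mathsf A_j$ is a union of boundedly many $2^{j-1}$-boxes $B$. For each of them, $v$ is harmonic in $3B\subset\mathsf A_{j-1}\cup\mathsf A_j\cup\mathsf A_{j+1}$. By \eqref{trunc},
\[
o_j\le C\sum_B\big(\rho(B)(o_{j-1}+o_j+o_{j+1})\big)^{1/2}\le\tfrac1{10}(o_{j-1}+o_j+o_{j+1})+C\sum_B\rho(B).
\]
By Proposition \ref{key}, the numbers $x_j=\|o_j\|_p$ satisfy $x_j\le\frac1{10}(x_{j-1}+x_j+x_{j+1})+C_p2^{-j/2}$. For large $C_p'$, the sequence $C_p'(2^{-j/2}+2^{(j-J-1)/2})$ satisfies the reverse inequality and dominates $x_j$ at $j=0$ and $j=J+1$. Considering the largest difference between the two sequences, we see that it dominates $x_j$ for all $j$.

Since $\max v\le\sum_jo_j$, letting $J\to\infty$ shows that $\Gamma(\cdot,0)$ is almost surely finite. Fatou's lemma gives
\[
\|\osc_{\mathsf A_j}\Gamma(\cdot,0)\|_p\le C_p2^{-j/2}.
\]
In particular $\Gamma(z,0)$ has a limit as $|z|\to\infty$. This limit is zero: given $\omega$, the nonnegative supermartingale $\Gamma(X_t,0)$ has mean tending to zero, and the walk leaves every finite set. Summing the oscillations over the annuli from $z$ outwards proves the theorem.
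\end{proof}

Theorem \ref{green} gives $\int_0^\infty\Pp(|X_t|\le r)\,dt\le Cr^{3/2}$ for $r\ge1$. Hence $\wh E(\lambda)\ge r^2(\lambda^{-1}-Cr^{3/2})$. Taking $r=c\lambda^{-2/3}$ we get, for small $\lambda$,
\begin{equation}\label{lower}
\wh E(\lambda)\ge c\lambda^{-7/3}.
\end{equation}
Once the upper bound is known, Lemma \ref{transfer}(ii) turns this into $E(t)\ge ct^{4/3}$.

\section{Proof of the upper bound for $d=2$}\label{s:upper}

Let $0<\lambda\le1/2$ and $D=D(\lambda)$. Write $u(z)$ for the value of $u$ in the environment shifted by $z=(x,y)$. This is a stationary field with $(\lambda-\cL)u(z)=a(y)$. Thus $w(z):=x+u(z)$ satisfies $\cL w=\lambda u$. For an $r$-box $B$, write $|\cdot|$ for the norm of $\ell^2(3B)$. Since $D=\|u\|_+^2$,
\begin{equation}\label{apriori}
\E|u|^2\le Cr^2D/\lambda,\qquad\E\,\cE_{3B}(w)\le Cr^2(1+D).
\end{equation}

Let $v$ solve $\cL v=\lambda u$ at the non-boundary vertices of $3B$ and vanish elsewhere. Put $T=(\sum_{z,z'\in3B}\Gamma(z,z')^2)^{1/2}$. Theorem \ref{green} gives $\|T\|_p\le C_pr^{3/2}$. The Green function of the killed walk is at most $\Gamma$, so
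\[
|v|\le\lambda T|u|,\qquad\cE_{\Z^2}(v)=-2\sum_zv\,\cL v\le2\lambda^2T|u|^2 .
\]
The function $w-v$ is harmonic in $3B$. Therefore $\Omega_r:=r^{-1}\min_m\|u-m\|_{\ell^2(B)}$, where $m$ ranges over constants, satisfies
\[
\Omega_r\le C\Big(r+\sqrt{\rho(B)\cE_{3B}(w)}+\lambda\sqrt{\rho(B)T}\,|u|+\lambda r^{-1}T|u|\Big).
\]
Proposition \ref{key}, \eqref{apriori} and H\"older's inequality give
\begin{equation}\label{poinc}
\|\Omega_r\|_{3/2}\le C\big(r+r^{3/4}\sqrt{1+D}+r^{3/2}\sqrt{\lambda D}\big).
\end{equation}

Let $a_r$ and $u_r$ be the averages of $a(y)$ and $u(z)$ over $[0,r)^2$, and let $c_r=\E[a_ru_r]$. Then $c_1=D$ and $\|a_r\|_3\le Cr^{-1/2}$. Denote the averages over the four quarters of $[0,2r)^2$ by $a_r^k$ and $u_r^k$. By stationarity,
\[
c_r-c_{2r}=\frac14\,\E\sum_{k=1}^4(a_r^k-a_{2r})(u_r^k-m).
\]
Here $m$ may be any integrable random variable, because $\sum_k(a_r^k-a_{2r})=0$. Choosing the minimiser in $\Omega_{2r}$ and using \eqref{poinc}, we get
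\[
|c_r-c_{2r}|\le C\big(r^{1/2}+r^{1/4}\sqrt{1+D}+r\sqrt{\lambda D}\big).
\]
Sum over the powers of two below $R$, where $R\asymp\lambda^{-2/3}$ is a power of two. As $|c_R|\le R^{-1/2}\sqrt{D/\lambda}$, we obtain
\[
D\le C\lambda^{-1/3}+C\lambda^{-1/6}\sqrt{1+D}.
\]
Hence $D(\lambda)\le C\lambda^{-1/3}$, and Lemma \ref{transfer}(i) gives $E(t)\le Ct^{4/3}$. With \eqref{lower} and Lemma \ref{transfer}(ii), this proves Theorem \ref{main} for $d=2$. \qed

\section{Proof of Theorem \ref{main} for $d=3$}\label{s:three}

Let $O=\{1,2,3\}$ be the set of oriented directions. We keep $O$ in the notation so that the argument can be reused in Section \ref{s:mdm}. Put
\[
\vartheta(P)=\sum_{i=1}^3(1-\cos P_i),\qquad\nu(P)=\sum_{i\in O}\sin^2P_i\le2\vartheta(P).
\]

\subsection*{Fourier representation}
Let $\mathbb K$ be the disjoint union over $i\in O$ of the tori $\{k\in[-\pi,\pi)^3:k_i=0\}$, each with normalised Lebesgue measure. Write $i(k)$ for the index of the torus containing $k$. Oriented lines are labelled by pairs $l=(i,x)$ with $i\in O$ and $x_i=0$. The Fourier transform identifies $F\in L^2(\mathbb K^n)$ with a square-summable function $\check F$ of $n$ lines. Define
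\[
[F]:=\sum_{l_1,\dots,l_n\text{ distinct}}\check F(l_1,\dots,l_n)\,\omega(l_1)\cdots\omega(l_n).
\]
This is unchanged when the variables $k^1,\dots,k^n$ of $F$ are permuted. Terms of different degrees $n$ are orthogonal, also for $\|\cdot\|_\pm$. Let $P$ denote the sum of the variables of the function under consideration. Then $\tau_j[F]=[e^{\ii P_j}F]$, and so $-S[F]=[\vartheta(P)F]$.

Call $F$ \emph{ordered} if $|k^1|,\dots,|k^n|$ are in one fixed order on its support. The permuted copies of such an $F$ have disjoint supports up to null sets, and removing repeated lines can only decrease the norm. Thus
\begin{equation}\label{ordered}
\|[F]\|_\pm^2\le\int(\lambda+\vartheta(P))^{\pm1}|F|^2\qquad\text{for ordered }F .
\end{equation}

Multiplication by $\omega(i,0)$ either inserts the line $(i,0)$ into a product or deletes it. Therefore
\begin{equation}\label{Aformula}
A[F]=[A_+F]+\sum_m[A_mF]-2\sum_{m<m'}[A_{m,m'}F],
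\end{equation}
where $k$ denotes a new variable and
\begin{gather*}
A_+F=\ii\sin P_{i(k)}\,F,\qquad A_mF=\int\ii\sin P_{i(k^m)}\,F\,dk^m,\\
A_{m,m'}F=\ii\sin P_{i(k)}\iint_{i(k^m)=i(k^{m'})=i(k)}F\,dk^m\,dk^{m'} .
\end{gather*}
The last sum in \eqref{Aformula} corrects for the requirement that, when $l_m=(i,0)$ is deleted, no other line equals $(i,0)$. Variables with index $i$ do not contribute to $P_i$. Hence each sine above is bounded by $\sqrt{2\vartheta(P)}$, whether $P$ is taken before or after the operation.

\subsection*{The test function}
For $0<q\le1/10$ let
\[
\sigma(q)=\Big(\frac1\pi\log\frac1q\Big)^{1/2}-\frac12>0,\qquad\cD(P,q)=\vartheta(P)+\sigma(q)\nu(P).
\]
We shall use only that $\sigma$ is positive, that $\sigma(q)\to\infty$ as $q\to0$, and the following estimate. Uniformly in $0<q\le q_0\le1/10$, $|P|\le4q/3$ and $i\in O$,
\begin{equation}\label{integral}
\int_{i(k)=i,\ 4q\le|k|\le q_0}\frac{dk}{\cD(P+k,|k|)}=\sigma(q)-\sigma(q_0)+O(1).
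\end{equation}
To check this, note that the integrand is $(\sigma(|k|)+\frac12)^{-1}|k|^{-2}(1+O(q/|k|+|k|^2))$. The errors integrate to $O(1)$. The main term integrates to $\sigma(4q)-\sigma(q_0)$ if $4q\le q_0$, since $-\sigma'(q)=(2\pi q(\sigma(q)+\frac12))^{-1}$. Finally, $\sigma$ changes by $O(1)$ when its argument changes by a factor of at most $4$.

Fix $q_0$ so small that the integral in \eqref{integral} lies in $[\sigma(q)-C,\sigma(q)]$ for all $q\le q_0$. For small $\lambda$ let
\[
\mathcal K_n=\big\{4\sqrt\lambda\le|k^1|,\ \ 4|k^m|\le|k^{m+1}|\text{ for }m<n,\ \ |k^n|\le q_0\big\}.
\]
This set is empty for large $n$. On it we have $\frac23|k^n|\le|P|\le\frac43|k^n|$ and $\lambda\le C\vartheta(P)$. With $\cD_n=\cD(P,|k^n|)$, define
\[
F_1=\frac{\one_{\mathcal K_1}\one\{i(k^1)=1\}}{\cD_1},\qquad F_{n+1}=\frac{\one_{\mathcal K_{n+1}}A_+F_n}{\cD_{n+1}},\qquad\psi=\sum_{n\ge1}[F_n].
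\]
Changing the signs of all variables conjugates $F_n$, so $\psi$ is real. As $\phi=[\one\{i(k^1)=1\}]$, \eqref{integral} gives
\[
\sigma_\lambda:=(\phi,\psi)_\pi=\int F_1=\sigma(\sqrt\lambda)+O(1).
\]

\begin{lem}\label{residual}
Let $\mathcal R=(\lambda-G)\psi-\phi$. For small $\lambda$ we have $\|\psi\|_+^2+\|\mathcal R\|_-^2\le C\sigma_\lambda$.
\end{lem}

\begin{proof}
On $\mathcal K_n$ put
\[
\Sigma_n=\int_{4|k^n|\le|k|\le q_0}\frac{\sin^2P_{i(k)}}{\cD(P+k,|k|)}\,dk .
\]
Our choice of $q_0$ gives
\begin{equation}\label{diag}
0\le\sigma(|k^n|)\nu(P)-\Sigma_n\le C\vartheta(P).
\end{equation}
Let $a_n=\int\cD_n|F_n|^2$ and $b_n=\int\vartheta(P)|F_n|^2$. Then $a_1=\sigma_\lambda$ and $a_{n+1}=\int\Sigma_n|F_n|^2\le a_n-b_n$. Hence $\sum b_n\le\sigma_\lambda$, and \eqref{ordered} gives the bound on $\|\psi\|_+$.

Expand $\mathcal R$ by \eqref{Aformula}. The part of $\phi$ outside $\mathcal K_1$ has bounded $\|\cdot\|_-$ norm. We split the other terms into four groups for each $n$, and show that each group has $\|\cdot\|_-$ norm at most $C\sqrt{b_n}$. The groups have degree $n-1$, $n$ or $n+1$. Orthogonality then gives $\|\mathcal R\|_-^2\le C+C\sum b_n$, as required.

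\emph{(a) Main terms.} The restriction of $A_+F_{n-1}$ to $\mathcal K_n$, or of $\phi$ if $n=1$, is $\cD_nF_n$. Also $A_{n+1}F_{n+1}=-\Sigma_nF_n$, while $A_1F_1=0$. Together with $(\lambda-S)[F_n]$, these terms contribute
\[
\big[(\lambda+\vartheta(P)-\cD_n+\Sigma_n)F_n\big].
\]
By \eqref{diag} the multiplier is $O(\vartheta(P))$, and \eqref{ordered} applies.

\emph{(b) The part of $A_+F_n$ outside $\mathcal K_{n+1}$.} The piece with $|k|\ge4|k^n|$ is ordered and has $|k|>q_0$. There $\vartheta(P+k)\ge c$, so its squared norm is at most $Cb_n$.

Split the rest into the ordered pieces $|k^{m-1}|\le|k|<|k^m|$, $1\le m\le n+1$, with the conventions $|k^0|=0$ and $|k^{n+1}|=4|k^n|$. We have $\sin^2P_{i(k)}\le2\vartheta(P+k)$, and in the $m$th piece $k$ ranges over a set of measure at most $C|k^m|^2$. So this piece has squared norm at most
\[
C\int|k^m|^2|F_n|^2\le C16^{m-n}b_n .
\]
The norms sum to at most $C\sqrt{b_n}$.

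\emph{(c) The terms $A_mF_n$ with $m<n$.} These are ordered. Let $\widetilde F=\int|F_n|\,dk^m$. Since $|k^m|\le|k^{m+1}|$ on the support of $F_n$, Cauchy--Schwarz gives
\[
\|[A_mF_n]\|_-^2\le2\int\widetilde F^2\le C\int|k^{m+1}|^2|F_n|^2\le C16^{m-n}b_n .
\]
Again the norms are summable.

\emph{(d) The terms $A_{m,m'}F_n$.} Let $\widetilde F$ be as in (c), and let $F'=\int\widetilde F\,dk^{m'}$. On the support of $\widetilde F$ we have $|k^{m'}|\le4^{m'-n}$. So Cauchy--Schwarz gives $\int F'^2\le C16^{m'-n}16^{m-n}b_n$.

Split $A_{m,m'}F_n$ into ordered pieces according to the number $j$ of remaining variables that are larger than $|k|$ in modulus. In the $j$th piece, $k$ ranges over a set of measure at most $C16^{-j}$. By \eqref{ordered}, this piece has squared norm at most $C16^{-j}\int F'^2$. Summing the norms over $j$, $m$ and $m'$ gives $C\sqrt{b_n}$.
\end{proof}

\subsection*{Estimating $D(\lambda)$ using $\psi$}
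Since $(\lambda-G)(\psi-u)=\mathcal R$, we have $\|\psi-u\|_+\le\|\mathcal R\|_-$. Lemma \ref{residual} therefore gives $D(\lambda)=\|u\|_+^2\le C\sigma_\lambda$. In the other direction, $\lambda-G^*=2(\lambda-S)-(\lambda-G)$, so
\[
\sigma_\lambda=(u,(\lambda-G^*)\psi)_\pi=2(u,(\lambda-S)\psi)_\pi-D(\lambda)-(u,\mathcal R)_\pi\le C\sqrt{D(\lambda)\sigma_\lambda}.
\]
We conclude that
\begin{equation}\label{Dsigma}
D(\lambda)\asymp\sigma(\sqrt\lambda)\qquad\text{as }\lambda\to0 .
\end{equation}
Lemma \ref{transfer}, with $\Phi(t)=t\sqrt{\log t}$, now proves Theorem \ref{main} for $d=3$. \qed

\section{Bounds for the MdM model with $d_{\rm fix}=2$, $d_{\rm free}=1$}\label{s:mdm}

We prove Theorem \ref{mdm} by the argument of Section \ref{s:three}, taking $O=\{1,2\}$ and
\[
\sigma(q)=s(q)-\frac12,\qquad s(q)=\Big(\frac{3\sqrt2}{4\pi}\log\frac1q\Big)^{2/3}.
\]
For $q\le1/10$ we have $\sigma(q)\asymp s(q)\ge4/5$. Only \eqref{integral} needs to be checked again, and by symmetry we may take $i=1$.

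Let $\mathcal N(k)=s(|k|)k_2^2+k_3^2/2$. In polar coordinates, for $4q\le q_0$,
\[
\int_{4q\le|k|\le q_0}\frac{dk}{\mathcal N(k)}=\frac{\sqrt2}{2\pi}\int_{4q}^{q_0}\frac{d\varrho}{\varrho\sqrt{s(\varrho)}}=s(4q)-s(q_0).
\]
As before, $s$ changes by $O(1)$ when its argument changes by a factor of at most $4$. It remains to compare $1/\mathcal N(k)$ with the integrand of \eqref{integral}.

Put $q'=C_0q\sqrt{s(q)}$, with $C_0$ a large constant. For $|k|\ge q'$ we have
\[
\cD(P+k,|k|)^{-1}=\mathcal N(k)^{-1}\big(1+O(q'/|k|+|k|^2)\big),
\]
and the error integrates to $O(1)$. The range $4q\le|k|\le\min\{q',q_0\}$ consists of $O(\log(2+s(q)))$ dyadic shells, on all of which $s(|k|)\asymp s(q)$. On a shell where $|k|\asymp\varrho$,
\[
\cD(P+k,|k|)\ge c\big(\varrho^2+s(q)(P_2+k_2)^2\big),\qquad\mathcal N(k)\ge c\big(\varrho^2+s(q)k_2^2\big).
\]
So each shell contributes $O(s(q)^{-1/2})$ to either integral, and the total is $O(1)$.

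This proves \eqref{integral}, and hence \eqref{Dsigma}, which now reads $D(\lambda)\asymp(\log(1/\lambda))^{2/3}$. Lemma \ref{transfer}, with $\Phi(t)=t(\log t)^{2/3}$, completes the proof. \qed

\end{document}
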